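\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{background}[theorem]{Background}
\newtheorem{application}[theorem]{Application}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

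\title{Semisimple quantum cohomology and torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth projective variety with generically semisimple quantum cohomology has torsion-free topological $K$-theory, as predicted by Dubrovin's conjecture. The proof uses power operations that remain useful modulo $p$ when the idempotents have $p$ in their denominators.
\end{abstract}

\maketitle

\section{Overview}

\subsection{The torsion problem}
Let $X$ be a smooth connected complex projective variety. Its big quantum cohomology is a deformation of the ring $H^{\mathrm{even}}(X;\bQ)$, over a ring of power series in Novikov and bulk variables. It is \emph{generically semisimple} if, over the algebraic closure of the fraction field, it has a basis of orthogonal idempotents $e_1,\dots,e_r$. Semisimplicity of the small quantum product is a sufficient condition. The following was proposed for Fano varieties in \cite{dubrovin}; for the removal of that restriction, see \cite{bayer} and \cite[Section 1.4]{hmt}.

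\begin{conjecture}[Dubrovin] \label{th:dubrovin}
The quantum cohomology of $X$ is generically semisimple if and only if the derived category of $X$ has a full exceptional collection.
\end{conjecture}

Write $K^*(X)$ for complex topological $K$-theory. A full exceptional collection gives a resolution of the diagonal, from which one sees that its members form a $\bZ$-basis of $K^0(X)$, and that $K^1(X) = 0$. The conjecture therefore predicts that a condition on \emph{rational} Gromov-Witten invariants rules out torsion at \emph{every} prime, even though those invariants vanish whenever a torsion class is inserted. This is the prediction we will prove.

\subsection{State of the art}
The general consequences of semisimplicity that we know of concern cohomology in characteristic zero.

\begin{background} \label{th:hmt}
If the quantum cohomology of $X$ is generically semisimple, then $H^{\mathrm{odd}}(X;\bQ) = 0$, and $h^{i,j}(X) = 0$ for $i \neq j$. This is \cite[Theorem 1.3]{hmt}, which extends a result of Bayer and Manin \cite{bayer-manin}. The proof uses supercommutativity and Euler vector fields, and does not see torsion.
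\end{background}

\begin{background}
Semisimplicity has been established for large classes of varieties. For instance, it is preserved by blowing up points \cite{bayer}, and it holds for all flag varieties \cite{llyz}. In such examples, one reads off the integral topology from the construction of $X$. On the other side of Conjecture \ref{th:dubrovin}, integral restrictions that follow from having a full exceptional collection are discussed in \cite{gkms}.
\end{background}

\begin{background} \label{th:seidel}
Our starting point is Seidel's work \cite{seidel}. For a monotone symplectic manifold, he inserts an idempotent at $p^m$ symmetrically placed points of a sphere, and obtains a $p$-adic splitting of the quantum connection in the limit $m \to \infty$. He assumes that the idempotent is $p$-integral, and that cohomology has no $p$-torsion. The remarks closing \cite[Section 1]{seidel} explain why one cannot simply clear denominators: multiplying the input by $p$ multiplies the operation by $p^{p^m}$, which is zero in the positive degree cohomology of $\bZ/p^m$. For the torsion problem, we have no choice about which primes to consider, so this difficulty has to be faced.
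\end{background}

\subsection{Integer coefficients}
Our main theorem needs no Fano or convergence hypothesis, and no information about the denominators of the $e_i$.

\begin{theorem} \label{th:main}
Let $X$ be a smooth connected complex projective variety whose big quantum cohomology is generically semisimple. Then $K^0(X)$ is a free abelian group, and $K^1(X) = 0$.
\end{theorem}

\begin{corollary} \label{th:cohomology}
For such an $X$, one has $H_1(X;\bZ) = 0$, and $H^*(X;\bZ)$ has no $p$-torsion for any prime $p \geq \dim_{\bC}(X) - 1$. In particular, if $\dim_{\bC}(X) \leq 3$, the integral cohomology is torsion-free.
\end{corollary}

\begin{application}
Read backwards, the theorem is an obstruction to semisimplicity which goes beyond Background \ref{th:hmt}, and which can be applied without computing any Gromov-Witten invariants. The Artin-Mumford threefold \cite{artin-mumford} and the blowup of $\bP^5$ along an Enriques surface are rationally connected and satisfy the conditions of Background \ref{th:hmt}. Both have $2$-torsion in $K$-theory, so neither has generically semisimple quantum cohomology.
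\end{application}

\subsection{Idea of the construction}
We replace quantum cohomology by Givental's permutation-equivariant quantum $K$-theory. Insert a class at $k$ unordered points moving on the affine line, and let $q$ record the weights of the $\bC^*$-action on that line. The answer is a rational function of $q$, with denominator
\begin{equation}
(q)_k = (1-q)(1-q^2)\cdots(1-q^k).
\end{equation}
For the unit class, the sum over $k$ is the $q$-exponential $\sum_k z^k/(q)_k$. For $p^N$ times the unit, it is the $p^N$-th power of that series. Modulo $p$, that power is a Frobenius twist, so it is far from trivial: its coefficients still have poles at $q = 1$ of essentially the largest possible order. In this way, pole growth modulo $p$ tells $p^N$ apart from zero, and that allows us to clear denominators.

Now take $Y = X^{r+1}$. Each idempotent $e_{i_0} \otimes \cdots \otimes e_{i_r}$ of $Y$ has a repeated index, hence is fixed by some transposition $\sigma$. It can then be obtained by letting two branch points of a double cover collide, where the covering involution acts on $Y$ by $\sigma$. Inserting it $k$ times amounts to using a reducible curve $y^2 = h(w)^2$, with $\deg(h) = k$. That curve can be smoothed, and afterwards its two sheets are indistinguishable. So the $\sigma$-antisymmetric part of the operation ought to vanish. What is true is that it is supported on a locus of about half the dimension, and therefore has the smaller denominator $(q)_{\lfloor k/2 \rfloor}$.

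A nonzero multiple of the unit is a sum of such classes. Comparing the two growth rates shows that antisymmetrization over all $r+1$ factors is zero modulo $p$. Hence $K^0(X)/p$ has dimension at most $r$, which leaves no room for torsion.

\begin{remarks}
(i) We do not prove Conjecture \ref{th:dubrovin} itself. The argument constructs no exceptional objects, and says nothing about Chow groups or Stokes matrices.

(ii) The $q$-exponential and the graph space formalism are taken from \cite{givental7, givental10}. The algebra in Section \ref{sec:twisted} is a $K$-theoretic case of that in \cite{jkk}. A link between quantum $K$-theory at roots of unity and characteristic $p$ appears in \cite{koroteev-smirnov}. Our expectation that denominators should be harmless came from the theorem that $K(1)$-local algebraic $K$-theory of rings is unchanged by inverting $p$ \cite{bcm}, although that theorem is not used here.
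\end{remarks}

\section{Quantum $K$-theory}

\subsection{Conventions}
From now on, $X$ is as in Theorem \ref{th:main}, and $K = K^0$. By Background \ref{th:hmt}, $X$ has no odd rational cohomology. Set
\begin{equation}
r = \mathrm{rank}\, K(X), \qquad n = r+1, \qquad Y = X^n.
\end{equation}
Choose ample line bundles $A_i$ on $X$ which are squares, and which form a basis of the rational N\'eron-Severi group. A curve class $d$ in $Y$ is given the weight $Q^d = \prod_i Q_i^{d \cdot A_i^{\boxtimes n}}$. Choose $S_n$-equivariant classes $\phi_a$ on $Y$ whose underlying classes form a basis of $K(Y)^{S_n} \otimes \bQ$. Our ground ring and bulk parameter are
\begin{equation} \label{eq:bulk}
\Lambda = \bZ[[Q,x]], \qquad t = \textstyle\sum_a x_a \phi_a.
\end{equation}
We write $K(\cdot)_\Lambda = K(\cdot) \otimes \Lambda$, and $F$ for the algebraic closure of the fraction field of $\Lambda$. Further formal variables $z$ or $z_i$ will be adjoined when needed. Convolution makes $K(Y \times Y)$ into a ring acting on $K(Y)$. Permutations of the factors of $Y$ are regarded as elements of that ring, through their graphs.

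Any $v \in K(Y)_\Lambda$ is a sum of $\bZ/2$-graded vector bundles weighted by monomials. Taking the external tensor power, with Koszul signs and with weights multiplied, gives a class $v^{\boxtimes k} \in K_{S_k}(Y^k)_\Lambda$. These are the power operations of \cite{atiyah}. They depend only on $v$, are compatible with products, pullbacks and holomorphic pushforwards, and satisfy
\begin{equation} \label{eq:addition}
(v+v')^{\boxtimes k} = \sum_{i+j = k} \mathrm{Ind}_{S_i \times S_j}^{S_k} \big( v^{\boxtimes i} \boxtimes (v')^{\boxtimes j} \big).
\end{equation}

Given a moduli problem for genus zero stable maps, its \emph{correlator} is formed as follows. Add $l$ further marked points, called background points. Take the virtual structure sheaf \cite{lee}, possibly tensored with a perfect complex. Push it forward along all evaluation maps, equivariantly for the permutations of marked points being considered, and pass to topological $K$-theory. Multiply by $t^{\boxtimes l}$ and by the other inserted classes, push forward to the factors which carry no insertion, and take invariants under the permutations. Finally, sum over $l$ and $d$ with weights $Q^d$. None of these steps requires rational coefficients.

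The three-point correlator, and the class $G = 1 + (\text{two-point correlator}) \in K(Y \times Y)_\Lambda$, define a product and a pairing:
\begin{equation}
a \star b = G^{-1} \big(\text{three-point correlator with insertions $a,b$}\big), \qquad (a,b) = \chi(a \otimes Gb).
\end{equation}
With these, $R = K(Y) \otimes F$ is a commutative Frobenius algebra with unit $1$ \cite{givental-wdvv, givental7}. The group $S_n$ acts on it.

\subsection{Double covers}
Let $\sigma \in S_n$ be a transposition, with fixed locus $Y^\sigma \cong X^{n-1}$. A \emph{$\sigma$-stable map} is an admissible double cover $\tilde{C} \to C$ of a connected nodal genus zero curve, together with an equivariant map $\tilde{C} \to Y$, such that the automorphism group is finite. Equivalently, it is a twisted stable map to $[Y/\sigma]$; see \cite{acv, agv, jkk}, and \cite{tonita-tseng} for the $K$-theoretic version. Its Novikov weight is defined using half the degree of $\tilde{C}$, which is why the $A_i$ were taken to be squares. There are three kinds of marked points:
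\begin{itemize}
\item \emph{Branch points}, which evaluate to $Y^\sigma$. Every smooth branch point is marked.
\item \emph{Ordinary points} of $C$, which evaluate to $[Y/\sigma]$, and hence accept $\sigma$-equivariant classes. Background points are of this kind.
\item \emph{Lifted points}, meaning ordinary points with a chosen preimage in $\tilde{C}$. They evaluate to $Y$.
\end{itemize}
If there are no branch points, then a lifted point singles out one sheet, and we recover stable maps to $Y$. Define $G' \in K(Y^\sigma \times Y^\sigma)_\Lambda$ to be $1$ plus the correlator with two branch points.

We use the standard properties of virtual structure sheaves \cite{lee, qu, agv}. They are virtual pullbacks from the smooth stack of prestable domains; for $\sigma$-stable maps, the relative obstruction theory is given by the invariant part of $H^*(\tilde{C},TY)$. They are compatible with forgetting an ordinary point. They are also compatible with cutting a node, by refined pullback along the diagonal of $Y^\sigma$ if the cover is ramified at that node, and along the diagonal of $[Y/\sigma]$ if not. If one side of an unramified node has a lifted point and no branch points, the lift extends to the node, and one can use the diagonal of $Y$.

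\begin{lemma} \label{th:cutting}
Forget the map to $Y$ and the background points, and stabilize the domain. In the resulting moduli space, take boundary divisors $D_1,\dots,D_k$ which meet transversally. Inserting $\cO_{D_1 \cap \cdots \cap D_k}$ into a correlator amounts to cutting the $k$ nodes, and joining the correlators of the pieces by $G^{-1}$ at unramified nodes, and by $(G')^{-1}$ at ramified ones. If identical pieces are permuted, the formula holds equivariantly, with those pieces forming an external power.
\end{lemma}

\begin{proof}
This is the argument of \cite{givental-wdvv, lee}. In the stack of prestable domains whose components are labeled by degrees, the preimage of $D_i$ is a reduced normal crossing divisor $\tilde{D}_i = \bigcup_\beta D_{i\beta}$. The index $\beta$ records the degree and the background points on one side of a node. Resolve its structure sheaf by
\begin{equation}
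0 \to \cO_{\tilde{D}_i} \to \bigoplus_\beta \cO_{D_{i\beta}} \to \bigoplus_{\beta < \beta'} \cO_{D_{i\beta} \cap D_{i\beta'}} \to \cdots
\end{equation}
The nodes in any nonempty intersection lie along a chain, which orders them canonically. A term with $j+1$ nodes contributes $(-1)^j (G-1)^j$, or the same with $G'$, and these add up to the inverse. For several divisors, use the tensor product of the resolutions. It is equivariant under permutations, with the same Koszul signs as in the definition of external powers.
\end{proof}

\subsection{The ring $R$}
The semisimplicity assumption enters through the following statement.

\begin{lemma} \label{th:semisimple}
As an $F$-algebra with an $S_n$-action, $R$ is isomorphic to the algebra of functions on $\{1,\dots,r\}^n$.
\end{lemma}

\begin{proof}
We first prove the same thing for the fake quantum $K$-product $\bullet_\tau$, which is defined by integrating Chern characters against the virtual Todd class \cite[Section 5]{givental-tonita}. Identify $K(Y) \otimes \bQ$ with $H^*(Y;\bQ)$, and write $|\cdot|$ for half the cohomological degree. Let $\tau = \sum_a \tau_a h_a$, where $(h_a)$ is a homogeneous basis of the $S_n$-invariant part. Give $\tau_a$ degree $1-|h_a|$, and $Q^d$ degree $c_1(Y) \cdot d$. By the dimension formula, all monomials in the coefficient of a basis element $c$ in $a \bullet_\tau b$ have degree at least $|a|+|b|-|c|$. Those for which equality holds make up the cohomological quantum product.

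Multiply each monomial by $\epsilon$ to the power of its excess degree. This gives a finite free commutative algebra with an $S_n$-action over the domain $\bQ[\epsilon][[Q,\tau]]$, whose discriminant $\delta$ is homogeneous. Specialize to $\epsilon = 0$ and $\tau = \sum_i \mathrm{pr}_i^*\tau_X$, where $\tau_X$ is the general bulk class of $X$. By the product formula \cite{behrend}, the result is the $n$-th tensor power of the quantum cohomology of $X$. That is generically semisimple, and its spectrum is the $S_n$-set in the statement. Hence $\delta \neq 0$, and by homogeneity $\delta|_{\epsilon = 1} \neq 0$. Over the connected scheme where $\delta$ is invertible, we have a finite \'etale cover, so all its geometric fibres are isomorphic $S_n$-sets. This proves the claim for $\bullet_\tau$.

To pass to $\star$, add to $t$ a formal input $u \in K(Y) \otimes \bQ$, inserted at points which are not permuted. Let $\mathcal{J}(u,q)$ be the resulting $J$-function. It satisfies the quantum differential equation \cite{givental-wdvv, givental7}
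\begin{equation} \label{eq:qde}
(1-q)\partial_a\partial_b \mathcal{J} = \partial_{a \star b} \mathcal{J},
\end{equation}
where derivatives are with respect to $u$. By \cite[Theorem 1(i)]{givental10}, the expansion of $\mathcal{J}$ at $q = 1$ lies on the overruled Lagrangian cone of the fake theory. Explicitly, that means
\begin{equation}
\mathcal{J} = (1-q)\, S_{\tau}\, \omega,
\end{equation}
where $S_\tau$ is the fundamental solution of $(1-q)\partial_a S_\tau = S_\tau \circ (a \bullet_\tau \cdot)$, the class $\tau = \tau(Q,x,u)$ is uniquely determined, and $\omega$ is a power series in $q-1$ which is congruent to $1$ modulo $(Q,x,u)$. Substitute this into \eqref{eq:qde}, cancel $S_\tau$, and set $q = 1$. The outcome is that
\begin{equation}
\partial_a \tau \bullet_\tau \partial_b \tau = \partial_{a \star b}\, \tau.
\end{equation}
Modulo $(Q) + (x,u)^2$ we have $\mathcal{J} = 1-q+t+u$, and therefore $\tau = t+u$. Now set $u = 0$. By uniqueness, $\tau$ is $S_n$-invariant, and $a \mapsto \partial_a\tau$ is equivariant. Moreover, $x \mapsto \tau$ is an invertible change of variables over $\bQ[[Q]]$, and $a \mapsto \partial_a\tau$ is an isomorphism of algebras.
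\end{proof}

\subsection{Products of twisted classes\label{sec:twisted}}
Take $\eta,\eta' \in K(Y^\sigma)_\Lambda$. Insert them into the correlator with two branch points and one lifted point, and apply $G^{-1}$. This defines a symmetric $\Lambda$-bilinear product $\eta \cdot \eta' \in K(Y)_\Lambda$.

\begin{lemma} \label{th:twisted-ideal}
The products $\eta \cdot \eta'$ span the ideal in $R$ consisting of functions supported on the $\sigma$-fixed points of $\{1,\dots,r\}^n$.
\end{lemma}

\begin{proof}
Take the same correlator, but now insert $a \in K(Y)_\Lambda$ at the lifted point, and nothing at the branch points. Composing the result with $(G')^{-1}$ gives an endomorphism $T_a$ of $K(Y^\sigma)_\Lambda$. Modulo $(Q,x)$ only constant maps from a genus zero cover contribute, so $T_a$ reduces to multiplication by $a|Y^\sigma$.

Consider stable double covers with two branch points and two lifted points. If such a cover is smooth, it is $\bP^1$ with the involution $\xi \mapsto -\xi$ and two chosen points $\xi_1,\xi_2$. The ratio $\xi_1/\xi_2$ identifies the moduli space with $\bP^1$. At $0$ there is a ramified node, and at $\pm 1$ an unramified one. These three points have the same class in $K$-theory, so Lemma \ref{th:cutting} gives
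\begin{equation}
T_a T_b = T_{a \star b} = T_{a \star \sigma(b)}.
\end{equation}
The map $T_1$ is idempotent and invertible, hence the identity. Thus $R' = K(Y^\sigma) \otimes F$ is an $R$-module, on which $b$ and $\sigma(b)$ act in the same way. It is cyclic, because the classical restriction map $K(Y) \to K(Y^\sigma)$ is onto. By Lemma \ref{th:semisimple}, it must be the module of functions on some set of $\sigma$-fixed points. Since $\dim(R') = r^{n-1}$, all the fixed points occur.

By definition, $(\eta \cdot \eta', a) = \chi(\eta \otimes G'T_a\eta')$. Hence, the orthogonal complement of the span of the products is the annihilator of $R'$. That annihilator consists of the functions vanishing at all fixed points, and the result follows.
\end{proof}

\begin{corollary} \label{th:relation}
There is a nonzero $c \in \Lambda$ and a relation
\begin{equation} \label{eq:relation}
g_1 + \cdots + g_s = c \cdot 1 + g_1' + \cdots + g_s' \quad \text{in } K(Y)_\Lambda,
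\end{equation}
in which every $g_i$ and $g_i'$ has the form $-\eta \cdot \eta$, for some transposition $\sigma$ and some $\eta \in K(Y^\sigma)_\Lambda$.
\end{corollary}

\begin{proof}
Since $n > r$, every point of $\{1,\dots,r\}^n$ is fixed by a transposition. By Lemma \ref{th:twisted-ideal}, the products for all $\sigma$ together span $R$. Hence, a nonzero $\Lambda$-multiple of $1$ is a sum of such products, up to an error which is $\bZ$-torsion. Multiply by an integer to remove the error, and then use $4\,\eta \cdot \eta' = (\eta+\eta') \cdot (\eta+\eta') - (\eta-\eta') \cdot (\eta-\eta')$.
\end{proof}

\section{The operation and its poles}

\subsection{Construction}
Consider genus zero stable maps to $Y \times \bP^1$ which have degree $1$ over $\bP^1$. The image of a marked point in $\bP^1$ will be called its \emph{position}. Apart from the background points, whose positions are unrestricted, the marked points are:
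\begin{itemize}
\item an output, with position $\infty$;
\item an input, with position $w_0 \in \bA^1$;
\item $k$ moving points, with positions $w_1,\dots,w_k \in \bA^1$.
\end{itemize}
The moduli stack $\cG$ is proper over $\bA^{k+1}$. The group $\bC^*$ acts on it through $\bP^1$, and we write $q$ for the character of the coordinate function $w$. When an equivariant coherent sheaf is pushed forward along the evaluation maps, each weight space is coherent, and the weights are bounded below. Correlators are therefore Laurent series in $q$. We call an expression \emph{regular} if the coefficient of each monomial in the other variables is a Laurent polynomial in $q$. We say that it has denominator $P(q)$ if its product with $P(q)$ is regular.

Temporarily, let $t$ and $v$ be any $K(Y)$-valued power series without constant term. Define $\Phi_t(v)$ to be $(1-q)$ times the sum, over all $k$, of the $S_k$-invariant correlators with $v^{\boxtimes k}$ inserted at the moving points. This is a series with coefficients in $K(Y \times Y)((q))$, regarded as a correspondence from the input to the output. Its constant term comes from $\cG = Y \times \bA^1$, and is the identity. Our operation is
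\begin{equation}
M_t(v) = \Phi_t(0)^{-1}\Phi_t(v).
\end{equation}

All denominator estimates will come from the following observation. It applies equally to $\sigma$-stable maps.

\begin{lemma} \label{th:support}
Suppose that a moduli stack is proper over an affine space of positions. Insert an equivariant perfect complex $\cE$ into its correlator. Let $f_1,\dots,f_j$ be homogeneous polynomials in the positions, of degrees $d_i>0$, invariant under the permutations being used. If the origin is their only possible common zero on the image of $\mathrm{supp}(\cE)$, then the correlator has denominator $\prod_i (1-q^{d_i})$.
\end{lemma}

\begin{proof}
Multiplying by that product is the same as tensoring $\cE$ with the Koszul complex of the $f_i$. The resulting complex has proper support, so only finitely many weights occur in its pushforward.
\end{proof}

For a series $b = \sum_\mu b_\mu \mu$ without constant term, where the $\mu$ are monomials and $b_\mu \in \bZ$, set
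\begin{equation} \label{eq:exponential}
E(b) = \prod_\mu \prod_{j \geq 0} (1-q^j\mu)^{-b_\mu}.
\end{equation}

\begin{proposition} \label{th:properties}
(i) Suppose that $t$ and $v_1,\dots,v_s$ do not involve the variables $z_1,\dots,z_s$. Then the part of $M_t(\sum_i z_iv_i)$ of total degree $k$ in those variables has denominator $(q)_k$.

(ii) $M_t(v+v') = M_t(v)\, M_{t+v}(v')$.

(iii) $M_t(v + b \cdot 1) = E(b)\, M_t(v)$.
\end{proposition}

\begin{proof}
(i) Apply Lemma \ref{th:support} to $w_0$ and the elementary symmetric functions of $w_1,\dots,w_k$. This proves the statement for $\Phi_t$. In particular $\Phi_t(0)$ is regular, and so is its inverse, since its constant term is $1$.

(ii) This is the usual factorization of graph space correlators. We give a proof that does not discard torsion. Let $\cG^\circ \subset \cG$ be the open substack where no component of the curve lies over $\infty$. Correlators still make sense there. Indeed, after embedding $Y$ into a projective space, $\cG^\circ$ maps properly to the product of an affine space of positions with a space of tuples of polynomials, taken up to scale, whose vector of leading coefficients is nonzero \cite{givental-equivariant}. That product is a vector bundle over projective space, whose fibre coordinates have positive weights.

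On $\cG^\circ$, there is no difference between moving points and background points. By \eqref{eq:addition}, the analogue of $\Phi_t(v)$ defined using $\cG^\circ$ depends only on $t+v$. Call it $J(t+v)$.

Stratify $\cG \setminus \cG^\circ$ according to the degree and the background points of the tail over $\infty$. After removing the strata with larger tails, each stratum is cut out by the smoothing parameter of the node at which the tail is attached. That parameter is a section of $q\mathcal{L}^{-1}$, where $\mathcal{L}$ is the cotangent line of the tail at the node. The local cohomology of $\cO^{\vir}$ along the stratum is therefore filtered, with one graded piece for each $j \geq 1$, whose class is $-(q\mathcal{L}^{-1})^j$ times the virtual structure sheaf of the stratum. Cutting the node gives
\begin{equation}
\Phi_t(v) = U_t\, J(t+v), \qquad U_t = 1 - \sum_{j \geq 1} q^j \big(\text{two-point correlator of } \mathcal{L}^{-j}\big).
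\end{equation}
Hence $M_t(v) = J(t)^{-1}J(t+v)$, which implies the claim.

(iii) Use \eqref{eq:addition}, and forget the $j$ points which carry $b \cdot 1$, remembering only their positions. This gives a map $\cG \to \cG' \times \bA^j$. It is a composition of contractions of trees of rational curves, so it pushes $\cO^{\vir}$ forward to $\cO^{\vir} \boxtimes \cO_{\bA^j}$, equivariantly. After taking invariants and summing over $j$, the extra factor is the character of the graded symmetric algebra on $b \otimes \bC[w]$, which is \eqref{eq:exponential}.
\end{proof}

We now return to the $t$ from \eqref{eq:bulk}. The main step in the proof is this improvement of Proposition \ref{th:properties}(i).

\begin{proposition} \label{th:half}
Let $\sigma$ be a transposition, and $\eta \in K(Y^\sigma)_\Lambda$. The coefficient of $z^m$ in
\begin{equation}
(1-\sigma)\, M_t(-z\, \eta \cdot \eta)
\end{equation}
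has denominator $(q)_{\lfloor m/2 \rfloor}$.
\end{proposition}

\subsection{Pairs of branch points}
The geometry behind Proposition \ref{th:half} involves only the domain curves. Let $\cH = \cH_{k,N}$ be the moduli stack of stable admissible double covers $\tilde{C} \to C$, where $C$ has genus zero and comes with a degree $1$ map to $\bP^1$. The marked points are:
\begin{itemize}
\item a lifted output with position $\infty$, and a lifted input with position $w_0 \in \bA^1$;
\item $2k$ branch points, with positions $w_1,\dots,w_{2k} \in \bA^1$;
\item $N$ ordinary points, called auxiliary, with positions $w_{2k+1},\dots,w_{2k+N} \in \bA^1$.
\end{itemize}
This is a smooth Deligne-Mumford stack with normal crossing boundary, and is proper over $\bA^{2k+N+1}$. It carries an action of $S_{2k} \times S_N \times \bC^*$.

For two branch points $i,j$, let $D_{ij} \subset \cH$ be the divisor where a node separates them from all other marked points and from the component that covers $\bP^1$. A \emph{matching} $I$ is a set of disjoint pairs in $\{1,\dots,2k\}$. We write
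\begin{equation}
D_I = \bigcap_{\{i,j\} \in I} D_{ij}, \qquad 2D_I = \bigcap_{\{i,j\} \in I} 2D_{ij},
\end{equation}
where the second intersection is a nonreduced closed substack. For $I = \emptyset$, both are $\cH$.

Fix a matching $I_0$ which has $k$ pairs. Its stabilizer is $S_2 \wr S_k$. On $D_{I_0}$, the cover is trivial away from the $k$ tails that carry the branch points. Hence $D_{I_0} = D^+ \sqcup D^-$, where the input lies on the same sheet as the output for $D^+$, and on the other sheet for $D^-$. Correspondingly, $2D_{I_0} = 2D^+ \sqcup 2D^-$.

\begin{lemma} \label{th:complexes}
There are equivariant perfect complexes $\cF^\pm$ on $\cH$ with the following properties.

(i) At any point of $\mathrm{supp}(\cF^\pm)$, the number of branch points with any given position is even. If that number is $2$, the position is shared by the input or by an auxiliary point.

(ii) In equivariant $K$-theory, with $\sgn_k$ the sign character of $S_k$,
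\begin{equation} \label{eq:difference}
[\cF^+] - [\cF^-] = (-1)^k\, \mathrm{Ind}_{S_2 \wr S_k}^{S_{2k}} \Big( \sgn_k \otimes \big( [\cO_{2D^+}] - [\cO_{2D^-}] \big) \Big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: The affine model.} Consider
\begin{equation}
\begin{aligned}
B_k &= \{ (f,w_0,y) \,:\, f \text{ monic of degree } 2k, \; y^2 = f(w_0) \}, \\
Z_k^\pm &= \{ (h^2,w_0,\pm h(w_0)) \,:\, h \text{ monic of degree } k \}.
\end{aligned}
\end{equation}
The $Z_k^\pm$ are smooth closed subvarieties of $B_k$. For $k \geq 1$, one can eliminate the constant coefficient of $f$. Thus $B_k$ is an affine space whose coordinates have positive weights, with $y$ having weight $k$. On such a space, an equivariant $K$-theory class is determined by its Hilbert series. Therefore
\begin{equation} \label{eq:same-class}
[\cO_{Z_k^+}] = [\cO_{Z_k^-}] \in K_0^{\bC^*}(B_k) \quad \text{for } k \geq 1.
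\end{equation}
In contrast, $Z_0^\pm$ are the two connected components of $B_0$.

\emph{Step 2: Maps to the model.} For a matching $I$, let $f_I(w) = \prod (w-w_i)$, where the product is over the unmatched branch points. A smooth cover in $\cH$ has the equation $y^2 = f_\emptyset(w)$, and $y$ is determined by requiring that $y/w^k = 1$ at the output. The value of $y$ at the input is a rational function $y_\emptyset$ on $\cH$. Set
\begin{equation}
w_{ij} = \frac{w_i+w_j}{2}, \qquad \epsilon_{ij} = \frac{w_i-w_j}{2(w_0-w_{ij})}, \qquad y_I = \frac{y_\emptyset}{\prod_{\{i,j\} \in I} (w_0-w_{ij})}.
\end{equation}
The function $\epsilon_{ij}$ is a fractional linear transform of the cross-ratio of $i$, $j$, the input and the output. So it defines a morphism $\cH \to \bP^1$, which is zero on $D_{ij}$. We have
\begin{equation}
y_I^2 = f_I(w_0) \prod_{\{i,j\} \in I} (1-\epsilon_{ij}^2).
\end{equation}
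Since $\cH$ is normal, it follows that $y_I$ is a regular function near $D_I$. On $2D_{ij}$, both $\epsilon_{ij}^2$ and $(w_i-w_j)^2$ vanish. Hence we get a morphism
\begin{equation} \label{eq:to-model}
\big(f_I,w_0,y_I,(w_{ij})\big): 2D_I \longrightarrow B_I := B_{k-|I|} \times \bA^I.
\end{equation}
Write $Z_I^\pm = Z_{k-|I|}^\pm \times \bA^I$. For $I \subset I'$, define $B_{I'} \to B_I$ by multiplying $f$ by $(w-w_{ij})^2$, and $y$ by $w_0-w_{ij}$, for each pair in $I' \setminus I$. These maps are functorial in $I$, and send $Z_{I'}^\pm$ to $Z_I^\pm$. Under \eqref{eq:to-model}, they are compatible with the inclusions $2D_{I'} \subset 2D_I$.

\emph{Step 3: The complexes.} Set
\begin{equation}
\cF_I^\pm = \cO_{2D_I} \otimes^{\mathbf{L}}_{\bC[B_I]} \bC[Z_I^\pm],
\end{equation}
computed by the bar resolution, and regarded as a complex on $\cH$. Since $B_I$ and $\cH$ are smooth, it is perfect. Step 2 gives strictly functorial restriction maps $\cF_I^\pm \to \cF_{I'}^\pm$. Let $\cF^\pm$ be the total complex of
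\begin{equation} \label{eq:total}
\cF_\emptyset^\pm \longrightarrow \bigoplus_{|I| = 1} \cF_I^\pm \otimes \det(\bC^I) \longrightarrow \cdots \longrightarrow \bigoplus_{|I| = k} \cF_I^\pm \otimes \det(\bC^I),
\end{equation}
whose differentials are the alternating sums of restriction maps. The map $2D_I \to B_{k-|I|}$ is invariant under the stabilizer of $I$ in $S_{2k} \times S_N$. So \eqref{eq:same-class} shows that the terms with $|I|<k$ make the same contribution to $[\cF^+]$ and $[\cF^-]$. The remaining terms give (ii), because $\cF_{I_0}^\pm \simeq \cO_{2D^\pm}$.

\emph{Step 4: Supports.} On the support of any $\cF_I^\pm$, the polynomial $f_\emptyset$ is a square. This proves the first part of (i). Now take a point of $\cH$ where $w_i = w_j$, and where no other marked point has that position. Near that point, $w_i-w_j$ is an equation for $D_{ij}$. The matchings which contribute to \eqref{eq:total} there come in pairs $I$ and $I' = I \cup \{\{i,j\}\}$, where $I$ involves neither $i$ nor $j$. It is enough to show that each $\cF_I^\pm \to \cF_{I'}^\pm$ is a quasi-isomorphism near our point.

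\'Etale locally on $B_I$, we can separate off the two roots in question, and write
\begin{equation}
f = f' \cdot \big((w-w_{ij})^2 - \delta\big), \qquad y = y' \cdot (w_0-w_{ij}) \sqrt{1-\delta/(w_0-w_{ij})^2}.
\end{equation}
This identifies $B_I$ locally with $B_{I'} \times \bA^1$, where $\delta$ is the last coordinate. Since the two factors of $f$ are coprime, it identifies $Z_I^\pm$ with $Z_{I'}^\pm \times \{0\}$. The pullback of $\delta$ to $2D_I$ is $(w_i-w_j)^2/4$. That is not a zero divisor, and it cuts out $2D_{I'}$. The two derived tensor products therefore agree.
\end{proof}

\subsection{Proof of Proposition \ref{th:half}}
Take the correlator that defines $\eta \cdot \eta$, with $\eta^{\boxtimes 2}$ inserted, and remember the action of $S_2$ exchanging the branch points. Its trivial and sign parts give a decomposition
\begin{equation}
\eta \cdot \eta = \gamma_+ + \gamma_-.
\end{equation}
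Both summands are naturally $\sigma$-equivariant classes, where $\sigma$ acts by changing the lift of the third point.

For an auxiliary point $j$, let $L_j$ be the line bundle on $\cH$ formed by the cotangent lines of $C$. Consider
\begin{equation}
\cE_j = \mathrm{Cone}\big( q\cO \xrightarrow{\;dw\;} L_j \big) \oplus \mathrm{Cone}\big( q\cO \xrightarrow{\;w_j-w_0\;} \cO \big)[1].
\end{equation}
Its class is $L_j - 1$. It is acyclic wherever no other marked point has position $w_j$, since $j$ then lies on the component that maps isomorphically to $\bP^1$.

Take $\sigma$-stable maps to $Y \times \bP^1$ whose domains have the marked points of $\cH_{k,N}$, together with background points. Insert $\eta^{\boxtimes 2k}$ at the branch points, $\gamma_-^{\boxtimes N}$ at the auxiliary points, and the pullback of
\begin{equation} \label{eq:insertion}
\cF^\pm \otimes \textstyle\bigotimes_j \cE_j.
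\end{equation}
Let $\Theta_{k,N}^\pm$ be $(1-q)$ times the resulting $(S_{2k} \times S_N)$-invariant correlator. We will look at these expressions in two ways.

First, we bound the denominator. Write $m = k+N$. Give each branch point mass $1/2$, and each auxiliary point mass $1$, so that the total mass is $m$. On the support of \eqref{eq:insertion}, each occupied position other than $w_0$ has mass at least $2$. This follows from Lemma \ref{th:complexes}(i) and the acyclicity of $\cE_j$. So there are at most $\lfloor m/2 \rfloor$ such positions. Suppose that the invariant polynomials
\begin{equation}
w_0, \qquad w_1^e + \cdots + w_{2k+N}^e \quad (1 \leq e \leq \lfloor m/2 \rfloor)
\end{equation}
all vanish at a point of the support. The Vandermonde determinant then shows that there can be no nonzero position. By Lemma \ref{th:support},
\begin{equation} \label{eq:theta-bound}
\Theta_{k,N}^\pm \text{ has denominator } (q)_{\lfloor m/2 \rfloor}.
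\end{equation}

Second, we compute $\Theta_{k,N}^+ - \Theta_{k,N}^-$ from \eqref{eq:difference}. Along $D^\pm$, the conormal bundle of $D_{ij}$ is the product of the two cotangent lines at the corresponding node of $C$. Write $L_{ij}$ for the one on the side of the output. The other one belongs to a rigid three-pointed tail. It is constant, and exchanging $i$ with $j$ acts on it by $-1$. Hence $\cO_{2D^\pm}$ has an equivariant filtration, with associated graded
\begin{equation}
\cO_{D^\pm} \otimes \bigotimes_{\{i,j\} \in I_0} \big( \cO \oplus (L_{ij} \otimes \sgn_2) \big).
\end{equation}
Cut off the $k$ tails using Lemma \ref{th:cutting}, and take $S_2^k$-invariants. Each tail becomes a moving point with insertion $\gamma_+ + \gamma_-L$. Here, $L$ is the cotangent line of the stabilized curve that remains after cutting. The factor $(-1)^k\sgn_k$ in \eqref{eq:difference} turns the $k$-th external power of that insertion into the $k$-th external power of its negative. Each auxiliary point is also a moving point, with insertion $\gamma_-(L-1)$, where $L$ refers to the same curve.

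The remaining cover is trivial, and the sheet containing the output gives a point of $\cG$. For $D^+$, the input lies on that sheet. For $D^-$, its evaluation map is composed with $\sigma$. Since
\begin{equation}
-(\gamma_+ + \gamma_-L) + \gamma_-(L-1) = -\eta \cdot \eta,
\end{equation}
the addition formula \eqref{eq:addition}, with $L$ treated as one more variable, yields
\begin{equation}
\sum_{k,N} z^{k+N} \big( \Theta_{k,N}^+ - \Theta_{k,N}^- \big) = \Phi_t(-z\, \eta \cdot \eta)\, (1-\sigma).
\end{equation}
Because $t$ and $\eta \cdot \eta$ are $\sigma$-invariant, $\sigma$ commutes with $\Phi_t(0)$ and $\Phi_t(-z\,\eta \cdot \eta)$. Multiplying by the regular series $\Phi_t(0)^{-1}$ and using \eqref{eq:theta-bound} completes the proof. \qed

\subsection{Proof of Theorem \ref{th:main}}
Consider the antisymmetrizer
\begin{equation}
\alpha = \sum_{\pi \in S_n} \sgn(\pi)\, \pi \in K(Y \times Y).
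\end{equation}

\begin{lemma} \label{th:sum}
Let $g_1,\dots,g_s$ be classes of the form allowed in Corollary \ref{th:relation}, and set $\theta = 1-1/(2s)$. Then the coefficient of $z^k$ in $\alpha M_t(zg_1 + \cdots + zg_s)$ has denominator $(q)_{\lfloor \theta k \rfloor}$.
\end{lemma}

\begin{proof}
It is enough to consider the coefficient of $z_1^{k_1} \cdots z_s^{k_s}$ in $\alpha M_t(\sum_j z_jg_j)$, where $\sum_j k_j = k$. Choose $i$ such that $k_i \geq k/s$, and let $\sigma$ be the transposition associated to $g_i$. We have $\alpha = \alpha'(1-\sigma)$, where $\alpha'$ is the sum of the even permutations. By Proposition \ref{th:properties}(ii),
\begin{equation}
\alpha M_t\big(\textstyle\sum_j z_jg_j\big) = \alpha' \circ (1-\sigma) M_t(z_ig_i) \circ M_{t+z_ig_i}\big(\textstyle\sum_{j \neq i} z_jg_j\big).
\end{equation}
By Propositions \ref{th:half} and \ref{th:properties}(i), our coefficient has denominator $(q)_{\lfloor k_i/2 \rfloor}(q)_{k-k_i}$. That polynomial divides $(q)_{\lfloor \theta k \rfloor}$, by \eqref{eq:binomial}.
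\end{proof}

\begin{proposition} \label{th:antisymmetrizer}
For every prime $p$, the class $\alpha$ lies in $pK(Y \times Y)$.
\end{proposition}

\begin{proof}
Otherwise, there is an additive map $\ell: K(Y \times Y) \to \bF_p$ with $\ell(\alpha) = 1$. Extend it to power series coefficientwise. From \eqref{eq:relation} and Proposition \ref{th:properties}(iii), we get
\begin{equation}
\ell\big( \alpha M_t(z\textstyle\sum_i g_i) \big) = E(zc)\; \ell\big( \alpha M_t(z\textstyle\sum_i g_i') \big).
\end{equation}
By Lemma \ref{th:sum}, both series $\ell(\cdots)$ lie in the ring $\cR_\theta$ from the Appendix. Both are equal to $1$ at $z = 0$, so they are units in that ring (Lemma \ref{th:ring}). Hence $E(zc) \in \cR_\theta$. Since $c \neq 0$, this contradicts Lemma \ref{th:growth}.
\end{proof}

Suppose that $K(X)$ has $p$-torsion. Then $K(X)/p$ has dimension at least $n = r+1$, so we can choose $a_1,\dots,a_n \in K(X)$ which are linearly independent modulo $p$. The group $K(X)/p$ injects into $K$-theory with $\bZ/p$-coefficients, which satisfies the K\"unneth formula \cite{araki-toda}. Hence, the $n!$ permutations of $a_1 \boxtimes \cdots \boxtimes a_n$ are linearly independent in $K(Y)/p$. In particular $\alpha(a_1 \boxtimes \cdots \boxtimes a_n)$ is not divisible by $p$, which contradicts Proposition \ref{th:antisymmetrizer}. So $K^0(X)$ is free.

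By Poincar\'e duality, the even $K$-homology of $X$ is free as well. The universal coefficient theorem then shows that $K^1(X)$ is torsion-free. Its rank is zero by Background \ref{th:hmt}. \qed

\begin{proof}[Proof of Corollary \ref{th:cohomology}]
A line bundle $L$ whose first Chern class is nonzero and torsion would give a nonzero torsion class $[L]-1$. So $H^2(X;\bZ)$ is torsion-free. Together with $b_1(X) = 0$, this shows that $H_1(X;\bZ) = 0$.

Let $d = \dim_{\bC}(X)$, and consider the $p$-local Atiyah-Hirzebruch spectral sequence. Classes of degree at most $2$ are permanent cycles. Differentials have torsion image, while $H^{2d-1}(X;\bZ) = 0$ and $H^{2d}(X;\bZ) = \bZ$. A nonzero differential therefore has length at most $2d-5$. On the other hand, all $p$-local differentials of length less than $2p-1$ vanish. For $p \geq d-1$ the spectral sequence thus degenerates, and $K^1(X) = 0$ implies that $H^{\mathrm{odd}}(X;\bZ_{(p)}) = 0$. Poincar\'e duality excludes $p$-torsion in even degrees.
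\end{proof}

\appendix
\section{Elementary estimates}
Gaussian binomial coefficients are polynomials, so
\begin{equation} \label{eq:binomial}
(q)_a (q)_b \text{ divides } (q)_m \text{ in } \bZ[q] \quad \text{whenever } a+b \leq m.
\end{equation}
Fix a prime $p$, and let $P = \bF_p[q^{\pm 1}][[Q,x]]$ be the ring of regular expressions modulo $p$. For $0<\theta<1$, let $\cR_\theta$ be the set of series $\sum_k a_kz^k$, with $a_k \in \bF_p((q))[[Q,x]]$, such that $(q)_{\lfloor \theta k \rfloor}\, a_k \in P$ for all $k$.

\begin{lemma} \label{th:ring}
$\cR_\theta$ is a ring, and each of its elements with $a_0 = 1$ is invertible in it.
\end{lemma}

This follows from \eqref{eq:binomial} and the geometric series.

\begin{lemma} \label{th:growth}
Let $c \in \Lambda$ be nonzero, but possibly divisible by $p$. Then the reduction of $E(zc)$ modulo $p$ does not lie in $\cR_\theta$ for any $\theta<1$.
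\end{lemma}

\begin{proof}
For any $b \in \Lambda$, we claim that
\begin{equation} \label{eq:numerators}
E(zb) = \sum_k \frac{b_k(q)}{(q)_k} z^k, \qquad \text{with $b_k$ regular and } b_k(1) = b^k.
\end{equation}
For a monomial $\mu$, Euler's identities give $b_k = \mu^k$ if $b = \mu$, and $b_k = (-\mu)^k q^{k(k-1)/2}$ if $b = -\mu$. The claim is preserved under sums, because $E$ takes sums to products, and Gaussian binomial coefficients specialize to ordinary ones at $q = 1$. The general case follows by passing to the $(Q,x)$-adic limit.

The ring $P$ embeds into $\bF_p[[Q,x]][[q-1]]$, so the order of vanishing at $q = 1$ is a valuation on it. If $j = p^ij'$ with $j'$ prime to $p$, then $1-q^j$ has order $p^i$. Hence, the order of $(q)_k$ is
\begin{equation} \label{eq:order}
\nu(k) = k + \sum_{i \geq 1} (p^i-p^{i-1}) \lfloor k/p^i \rfloor = (1-1/p)\, k\log_p(k) + O(k).
\end{equation}
Write $c = p^Nb$, where $b$ is not divisible by $p$. Then the $b_k$ from \eqref{eq:numerators} have order $0$. Modulo $p$,
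\begin{equation}
E(zc) = E(zb)^{p^N} = \sum_k \Big( \frac{b_k}{(q)_k} \Big)^{p^N} z^{p^Nk}.
\end{equation}
If this series were in $\cR_\theta$, we would have $p^N\nu(k) \leq \nu(\lfloor \theta p^Nk \rfloor)$ for all $k$. By \eqref{eq:order}, the ratio of the right hand side to the left hand side converges to $\theta<1$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acv} D. Abramovich, A. Corti, and A. Vistoli. Twisted bundles and admissible covers. \emph{Comm. Algebra} 31 (2003).

\bibitem{agv} D. Abramovich, T. Graber, and A. Vistoli. Gromov-Witten theory of Deligne-Mumford stacks. \emph{Amer. J. Math.} 130 (2008).

\bibitem{araki-toda} S. Araki and H. Toda. Multiplicative structures in mod $q$ cohomology theories I, II. \emph{Osaka J. Math.} 2 (1965) and 3 (1966).

\bibitem{artin-mumford} M. Artin and D. Mumford. Some elementary examples of unirational varieties which are not rational. \emph{Proc. London Math. Soc.} 25 (1972).

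\bibitem{atiyah} M. Atiyah. Power operations in $K$-theory. \emph{Quart. J. Math.} 17 (1966).

\bibitem{bayer} A. Bayer. Semisimple quantum cohomology and blowups. \emph{Int. Math. Res. Not.} (2004).

\bibitem{bayer-manin} A. Bayer and Yu. Manin. (Semi)simple exercises in quantum cohomology. In \emph{The Fano Conference}, Univ. Torino, 2004.

\bibitem{behrend} K. Behrend. The product formula for Gromov-Witten invariants. \emph{J. Algebraic Geom.} 8 (1999).

\bibitem{bcm} B. Bhatt, D. Clausen, and A. Mathew. Remarks on $K(1)$-local $K$-theory. \emph{Selecta Math.} 26 (2020).

\bibitem{dubrovin} B. Dubrovin. Geometry and analytic theory of Frobenius manifolds. In \emph{Proceedings of the ICM (Berlin, 1998)}, Vol. II.

\bibitem{gkms} S. Galkin, L. Katzarkov, A. Mellit, and E. Shinder. Minifolds and phantoms. arXiv:1305.4549.

\bibitem{givental-equivariant} A. Givental. Equivariant Gromov-Witten invariants. \emph{Int. Math. Res. Not.} (1996).

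\bibitem{givental-wdvv} A. Givental. On the WDVV equation in quantum $K$-theory. \emph{Michigan Math. J.} 48 (2000).

\bibitem{givental7} A. Givental. Permutation-equivariant quantum $K$-theory VII. General theory. arXiv:1510.03076.

\bibitem{givental10} A. Givental. Permutation-equivariant quantum $K$-theory X. Quantum Hirzebruch-Riemann-Roch in genus 0. \emph{SIGMA} 16 (2020), paper 031.

\bibitem{givental-tonita} A. Givental and V. Tonita. The Hirzebruch-Riemann-Roch theorem in true genus-0 quantum $K$-theory. In \emph{Symplectic, Poisson, and noncommutative geometry}, MSRI Publ. 62, 2014.

\bibitem{hmt} C. Hertling, Yu. Manin, and C. Teleman. An update on semisimple quantum cohomology and $F$-manifolds. \emph{Proc. Steklov Inst. Math.} 264 (2009).

\bibitem{jkk} T. Jarvis, R. Kaufmann, and T. Kimura. Pointed admissible $G$-covers and $G$-equivariant cohomological field theories. \emph{Compos. Math.} 141 (2005).

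\bibitem{koroteev-smirnov} P. Koroteev and A. Smirnov. On the quantum $K$-theory of quiver varieties at roots of unity. arXiv:2412.19383.

\bibitem{lee} Y.-P. Lee. Quantum $K$-theory I. Foundations. \emph{Duke Math. J.} 121 (2004).

\bibitem{llyz} C. Li, Z. Liu, T. Y. Yu, and C. Zhang. Convergence and semisimplicity of big quantum cohomology of flag varieties. arXiv:2610.28418.

\bibitem{qu} F. Qu. Virtual pullbacks in $K$-theory. \emph{Ann. Inst. Fourier} 68 (2018).

\bibitem{seidel} P. Seidel. $P$-adic splittings of the quantum connection. arXiv:2503.00500.

\bibitem{tonita-tseng} V. Tonita and H.-H. Tseng. Quantum orbifold Hirzebruch-Riemann-Roch theorem in genus zero. arXiv:1307.0262.

\end{thebibliography}

\end{document}
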